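# On the reciprocal cubes of the Fibonacci numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F_t$ and $L_t$ be the Fibonacci and Lucas numbers. We prove that $\sum_{t\ge1}1/F_t^3$ is irrational. We also prove that $\sum 1/F_t$ is not a quadratic irrationality, and that $1$, $\sum(-1)^tL_t/F_t^3$, $\sum L_t/F_t^5$, $\sum(-1)^tL_t/F_t^7$ are linearly independent over $\mathbb Q$.

## 1. Posing the question

The values of the Fibonacci zeta function $\zeta_F(s)=\sum_{t\ge1}F_t^{-s}$ raise the same questions as those of Riemann's function (see the survey [Mu]). The counterpart of Apéry's theorem has remained open.

**Problem 1.** *Is the number $\zeta_F(3)=\sum_{t\ge1}1/F_t^3$ irrational?*

The irrationality of $\zeta_F(1)$ was proved in 1989 by R. André-Jeannin [AJ], and P. Bundschuh and K. Väänänen [BV] showed that this number lies outside $\mathbb Q(\sqrt5)$. For even $s$, the transcendence of $\zeta_F(s)$ was deduced in [DNNS] from Nesterenko's theorem on modular functions. We know of no odd $s\ge3$ for which irrationality had been established.

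These sums are relatives of the $q$-zeta values $\zeta_q(s)=\sum k^{s-1}q^k/(1-q^k)$. For integral $1/q$, very-well-poised series were applied to the latter in [KRZ]. With the help of Andrews's transformation, F. Jouhet and E. Mosaki [JM] then showed that one of $\zeta_q(3),\zeta_q(5),\zeta_q(7),\zeta_q(9)$ is irrational.

We solve Problem 1 (Theorem 1) by means of an integrality result for certain Hankel minors (Theorem 2). Let $\alpha>1$ be a real quadratic unit with conjugate $\beta$, and put
$$\delta=\alpha\beta=\pm1,\qquad \omega=\alpha-\beta,\qquad U_t=\frac{\alpha^t-\beta^t}{\omega},\qquad V_t=\alpha^t+\beta^t .$$

**Theorem 1.** *The number $\zeta_F(3)$ is irrational. More generally, let $\varepsilon=\pm1$.*

(a) *The numbers $\ 1,\ \displaystyle\sum_{t\ge1}\frac{\varepsilon^t}{U_t},\ \sum_{t\ge1}\frac{(\varepsilon\delta)^t}{U_t^3}\ $ are linearly independent over $\mathbb Q$.*

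(b) *The number $\displaystyle\sum_{t\ge1}\frac{\varepsilon^t}{U_t}$ is not algebraic of degree at most $2$.*

(c) *The numbers $\ 1,\ \displaystyle\sum_{t\ge1}\frac{\delta^tV_t}{U_t^3},\ \sum_{t\ge1}\frac{V_t}{U_t^5},\ \sum_{t\ge1}\frac{\delta^tV_t}{U_t^7}\ $ are linearly independent over $\mathbb Q$.*

Problem 1 is the case $\alpha=(1+\sqrt5)/2$, $\varepsilon=-1$ of part (a).

## 2. Legendre-type preliminaries

Our argument has parallels with the two steps of W. Zudilin's solution [Zu1] of Schmidt's problem. First a Legendre transform is used to deal with high powers. Then a sum with hidden divisibility is rewritten as a multiple sum in which every term displays it. Our multiple sum comes from the Cauchy–Binet formula rather than from Andrews's transformation.

Hankel determinants were applied to $q$-series in [Be], [KRVZ] and [Zu2]. The idea of taking moments of a rational function with simple poles, and of estimating the whole determinant prime by prime, is that of A. Fauzan's work on $\zeta(5)$ [Fa]; see also [La].

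Let $y$ and $X$ be indeterminates and $q=\delta y^2$. Fix integers $c_r$, not all zero. We treat two cases in parallel:
$$\text{Case A:}\qquad w=y,\quad s\in\{1,3\},\quad f(z)=\sum_{r=0}^{(s-1)/2}\frac{c_rz^r}{(1-z)^{2r+1}};$$
$$\text{Case B:}\qquad w=1,\quad s=7,\quad f(z)=(1+z)\sum_{r=1}^{3}\frac{c_rz^r}{(1-z)^{2r+1}}.$$
Put $a_t=w^tf(q^t)$. At $y=\varepsilon/\alpha$ we have $q=\beta/\alpha$ and, in Cases A and B respectively,
$$a_t=\sum_r\frac{c_r(\varepsilon\delta^r)^t}{(\omega U_t)^{2r+1}},\qquad a_t=\sum_r\frac{c_r\delta^{rt}V_t}{(\omega U_t)^{2r+1}}.\tag1$$
At the conjugate point $y=\varepsilon/\beta$ every $a_t$ changes sign. Hence $\xi(y)=\sum_{t\ge1}a_t$ converges at both points, and
$$\xi(\varepsilon/\beta)=-\xi(\varepsilon/\alpha).\tag2$$

In Case A let $P(k)=\sum_rc_r\binom{k+r}{2r}$, the Legendre transform of the sequence $c_r/\binom{2r}r$. In Case B let $P(k)=\sum_rc_r\bigl(\binom{k+r}{2r}+\binom{k+r-1}{2r}\bigr)$. Then $P$ is an integer-valued polynomial, and
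$$f(z)=\sum_{k\ge0}P(k)z^k\quad(|z|<1),\qquad f(z)=-\sum_{k<0}P(k)z^k\quad(|z|>1).\tag3$$
In Case A we have $P(-1-k)=P(k)$ and $f(1/z)=-zf(z)$. In Case B we have $P(-k)=P(k)$, $P(0)=0$ and $f(1/z)=-f(z)$.

Define
$$\mu_k=P(k)\frac{wq^k}{1-wq^k}\quad(k\in\mathbb Z),\qquad T_j=w^{-j}\Bigl(X-\sum_{t=1}^ja_t\Bigr)\quad(j\ge0).$$
In Case B set $\mu_0=0$, and $T_{-j}=T_{j-1}$ for $j\ge1$. Then
$$(q^{-k}-w)\mu_k=wP(k),\qquad T_{j-1}=w\bigl(T_j+f(q^j)\bigr)\quad(j\ne0).\tag4$$

Let $n$ be a large odd integer, and choose
$$\text{Case A:}\qquad J=\{1,\dots,n\},\quad d=\tfrac{n-1}2,\quad h=n;$$
$$\text{Case B:}\qquad J=\{\pm1,\dots,\pm n\},\quad d=\tfrac{3n-1}2,\quad h=\tfrac{5n+1}2.$$
Put $D(z)=\prod_{j\in J}(1-q^jz)$. On the quotients of Laurent polynomials in $z$ by $D(z)$, define a linear functional by
$$\mathcal L(z^k)=\mu_k\quad(k\in\mathbb Z),\qquad \mathcal L\Bigl(\frac1{1-q^jz}\Bigr)=T_j\quad(j\in J).$$
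Our object is the Hankel matrix
$$M=M(y,X)=\Bigl(\mathcal L\bigl(z^{i+k-d}/D(z)\bigr)\Bigr)_{0\le i,k<h}.$$
Implied constants below do not depend on $n$.

**Theorem 2.** *There is a product $\Omega(y)$ of $O(n^2\log n)$ cyclotomic polynomials, counted with multiplicity, such that $\Omega\Delta\in\mathbb Z[X,y,y^{-1}]$ for every minor $\Delta$ of $M$, and $\deg\Omega\le(\theta+o(1))n^3$. Here*
$$\theta=\begin{cases}283/(54\pi^2)<0.532&\text{in Case A with }s=1,\\ 971/(108\pi^2)<0.912&\text{in Case A with }s=3,\\ 3107/(64\pi^2)<4.92&\text{in Case B.}\end{cases}$$

To pass from Theorem 2 to Theorem 1 we need a large minor that is nonzero and has small absolute value. Propositions 1 and 2 provide it. The first is a $q$-difference form of the classical Wronskian zero estimate.

**Proposition 1.** *For $y=\varepsilon/\alpha$ and any $X\in\mathbb C$, the rank of $M$ is at least $h-s-1$.*

*Proof.* Let the kernel have dimension $g\ge1$. Then there is a polynomial $A\ne0$ of degree at most $h-g$ such that $R=z^{-d}A/D$ satisfies $\mathcal L(z^kR)=0$ for $0\le k<h$. Put
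$$G(x)=R(1/x),\qquad B(x)=\mathcal L\Bigl(\frac{R(z)-R(1/x)}{1-xz}\Bigr).$$
In the partial fraction decomposition of $R$, a monomial contributes a Laurent polynomial to $B$, and $1/(1-q^jz)$ contributes $T_j-T_j/(1-q^j/x)$. So the poles of $G$ and $B$ in $\mathbb C^*$ are simple and lie among the points $q^j$, $j\in J$. Moreover, $B+T_jG$ is regular at $q^j$.

Consider the rational function
$$C(x)=wf(x)G(x)G(x/q)+G(x)B(x/q)-wG(x/q)B(x).$$
It has a pole of order at most $s+1$ at $x=1$. Its other poles in $\mathbb C^*$ lie among the $|J|+1$ points $q^j$ with $0\ne j\in J\cup(J+1)$. These poles are simple, because the coefficient of a double pole is a multiple of $wf(q^j)-T_{j-1}+wT_j=0$. Thus $C$ has at most $|J|+s+2$ poles in $\mathbb C^*$, counted with multiplicity.

By (3) and (4), both formal series $T^0(x)=\sum_{k\ge0}\mu_kx^k$ and $T^\infty(x)=-\sum_{k<0}\mu_kx^k$ satisfy
$$T(x/q)-wT(x)=wf(x).\tag5$$
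Expanding $R(z)/(1-xz)$ at $x=0$ and at $x=\infty$ and applying $\mathcal L$, we obtain
$$GT^0+B=\sum_{k\ge0}\mathcal L(z^kR)x^k=O(x^h),\qquad GT^\infty+B=O(x^{-1}).$$
If $\Psi$ is either of these two series, then (5) gives $C(x)=G(x)\Psi(x/q)-wG(x/q)\Psi(x)$. Therefore
$$\operatorname{ord}_0C+\operatorname{ord}_\infty C\ge h+1+|J|-\deg A\ge|J|+g+1 .$$
If $C\ne0$, comparison with the number of poles gives $g\le s+1$.

If $C=0$, then $-B/G$ is a rational solution of (5). Since $f$ has a pole at $1$, this solution has poles in $q^{\mathbb Z}$. Let $j_1\le j_2$ be their extreme exponents. The left side of (5) then has poles at both $q^{j_1}$ and $q^{j_2+1}$, whereas $f$ has a single pole. This is a contradiction. ∎

**Proposition 2.** *Let $y\in\{\varepsilon/\alpha,\varepsilon/\beta\}$ and $X=\xi(y)$. If $R$ is in the domain of $\mathcal L$ and $R=\sum_kr_kz^k$ on $|z|=1$, then*
$$\mathcal L(R)=\sum_{k\in\mathbb Z}r_k\mu_k.\tag6$$
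*The entries of $M$ have modulus at most $e^{-\lambda+O(n)}$. Here $\lambda=0$ in Case A with $y=\varepsilon/\alpha$, and $\lambda=n(n+1)\log\alpha$ otherwise.*

*Proof.* It suffices to check (6) for $R=1/(1-q^jz)$. Write $\sum'$ for $\sum_{k\ge0}$ if $|q|<1$, and for $-\sum_{k<0}$ if $|q|>1$. In Case B omit $k=0$. In these ranges $|wq^k|<1$. So for $j\ge0$, formula (3) gives
$$\sum\nolimits' q^{jk}\mu_k=\sum_{t\ge1}w^t\sum\nolimits' P(k)q^{(j+t)k}=\sum_{t\ge1}w^tf(q^{j+t})=T_j .$$
This is (6) for positive $j$. In Case B we have
$$\frac1{1-q^{-j}z}=1-\frac1{1-q^j/z},\qquad \mu_{-k}=-q^{-k}\mu_k .$$
For this function the right side of (6) is therefore $\sum'q^{(j-1)k}\mu_k=T_{j-1}=T_{-j}$, as required.

The numbers $\mu_k$ grow at most polynomially in $|k|$. By (6) and Cauchy's inequalities, $|\mathcal L(R)|$ is bounded by a constant times the maximum of $|R|$ on the annulus $\alpha^{-1}\le|z|\le\alpha$. On that annulus,
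$$\log|D(z)|=\sum_{j\in J}\max(0,\log|q^j|)+O(n)=\lambda+O(n).\qquad∎$$

## 3. The minors as multiple sums

Put $z_j=q^{-j}$ and $D_j=\prod_{i\in J,\,i\ne j}(1-q^{i-j})$, and let $e_j$ be the column $(z_j^i)_{0\le i<h}$. We have
$$\frac{z^m}{D(z)}=Q_m(z)+\sum_{j\in J}\frac{z_j^m}{D_j}\cdot\frac1{1-q^jz}.$$
The Laurent polynomial $Q_m$ has coefficients in $\mathbb Z[y,y^{-1}]$, because the extreme coefficients of $D$ are units of this ring. Its exponents lie in $[m,-1]$ if $m<0$ and in $[0,m-|J|]$ if $m\ge|J|$. Otherwise $Q_m=0$. Consequently
$$M=N+\sum_{j\in J}\gamma_je_je_j^{\mathsf T},\qquad N=\bigl(\mathcal L(Q_{i+k-d})\bigr),\qquad \gamma_j=\frac{T_jz_j^{-d}}{D_j}.\tag7$$

In Case B, up to a sign and a power of $q$, the weight $1/D_j$ equals
$$\frac{1-q^j}{(q;q)_{n-j}(q;q)_{n+j}},\qquad\text{where }(q;q)_m=\prod_{i=1}^m(1-q^i).$$
This is a well-poised kernel of the same shape as that of the inverse Legendre transform in [Zu1]. The symmetry $j\mapsto-j$ is what allows us to reach the exponent $7$.

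The Laplace and Cauchy–Binet expansions give the following standard formula.

**Proposition 3.** *For any matrix $N$ and scalars $\gamma_j$, the minor of $N+\sum_j\gamma_je_je_j^{\mathsf T}$ with row set $I$ and column set $I'$ equals*
$$\sum_{S\subset J}\ \prod_{j\in S}\gamma_j\sum_{\substack{H\subset I,\ H'\subset I'\\|H|=|H'|=|S|}}\pm\det(z_j^i)_{i\in H,\,j\in S}\,\det(z_j^i)_{i\in H',\,j\in S}\,\det N_{I\setminus H,\,I'\setminus H'}.\tag8$$

*Proof of Theorem 2.* The entries of $M$ are elements of $\mathbb Z[X,y,y^{-1}]$ divided by products of cyclotomic polynomials. Fix a root of unity $\eta$, and let $l$ be the order of $\delta\eta^2$. We bound the order of the pole at $y=\eta$ of each term of (8). For $t\ne0$, the function $1-q^t$ has a simple zero at $\eta$ if $l\mid t$, and no zero there otherwise. We write $x_+=\max(x,0)$.

*The factor $\det N$.* The entries of $N$ have at most simple poles. Let $k_+\ge0$ and $k_-\ge1$ be the least integers with $wq^{k_+}=1$ and $wq^{-k_-}=1$ at $\eta$, taken to be $\infty$ if there are none. In Case B we exclude $k_+=0$, so that $k_\pm=l$.

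A pole can occur in row $i$ only if $i-d\le-k_-$ or $i+h-1-d-|J|\ge k_+$. Since $2h-2-d-|J|\le d$, the number of such rows is at most
$$\rho(\eta)=(d+1-k_+)_++(d+1-k_-)_+ .$$
So the last factor in (8) has a pole of order at most $\min\{\rho(\eta),\,h-|S|\}$.

*Residue classes.* Call $j\in J$ *far* if $|j|\ge l$, and *near* otherwise. Then $T_j$ is regular at $\eta$ for near $j$, and has a pole of order at most $s$ for far $j$. Put $\kappa=1$ in Case A and $\kappa=2$ in Case B. A class $u$ modulo $l$ contains at most $\kappa$ near elements of $J$. The numbers $\nu_u$ of far elements in the classes satisfy
$$\sum_u\nu_u=\kappa(n+1-l)_+,\qquad \nu_u\le\kappa n/l.\tag9$$

*The well-poised cancellation.* Suppose that, in Case B, a class has two near elements $u$ and $u-l$, where $0<u<l$. At $y=\eta$ we have $a_{l-t}=-a_t$ for $0<t<l$. It follows that $T_{u-l}-T_u=T_{l-1-u}-T_u$ vanishes at $\eta$.

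Furthermore, for every $m$ the sum $\sum_{j\equiv u}z_j^m/D_j$ is regular at $\eta$. Indeed, for $y$ near $\eta$ it equals
$$-\frac1{2\pi i}\oint\frac{z^{m-1}\,dz}{D(z)},$$
taken over a fixed small circle around the common limit of the $z_j$ of this class.

For each such class we replace $T_j$ by $T_j-T_u$ in its coefficients $\gamma_j$, and absorb the difference into $N$. This changes $N$ by a matrix regular at $\eta$, so the bound for $\det N$ still holds. Now $\gamma_u=0$, and we may assume $u\notin S$.

*The contribution of one class.* Let a class have $\ell$ elements in $J$, of which $\nu$ are far, and let it meet $S$ in $b$ elements. Each of its $D_j$ vanishes to order $\ell-1$. Each of the first two determinants in (8) is divisible by the Vandermonde product of the $z_j$, $j\in S$, to which the class contributes a zero of order $\binom b2$. Thus the class contributes a pole of order at most $b(\ell-b)$, plus what comes from the factors $T_j$. There are three possibilities.

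- If $b\le\nu$, the total is at most $b(\nu+\kappa+s-b)$.
- If $b>\nu$ and the class has one near element, then $b=\ell$ and the total is at most $s\nu$.
- If $b>\nu$ and the class has two near elements, then $S$ contains all its elements except $u$. The total is at most $(\nu+1)+s\nu-1=(s+1)\nu$.

For $0\le b\le\nu$ and $c>0$ we have
$$b(\nu+c-b)\le g_c(\nu):=c\nu+\tfrac14(\nu-c)_+^2 .$$
Hence the class contributes at most $g_{s+\kappa}(\nu)$. In Case B it also contributes at most $b+g_8(\nu)$.

We combine the first of these bounds with $\rho(\eta)$ and the second with $h-|S|$, and sum over the classes using (9). Every minor then has a pole of order at most $E(\eta)$, where in Case A
$$E(\eta)=(s+1)(n+1-l)_++\frac{(n-(s+1)l)_+^2}{4l}+\rho(\eta),$$
and in Case B
$$E(\eta)=16(n+1-l)_++\frac{(n-4l)_+^2}{l}+\min\bigl\{h,\ 2(n+1-l)_++2(d+1-l)_+\bigr\}.$$

The number $E(\eta)$ depends only on the order of $\eta$. It is $O(n+n^2/l)$, and it vanishes unless that order is $O(n)$. Therefore
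$$\Omega(y)=\prod_\eta(y-\eta)^{\lfloor E(\eta)\rfloor}$$
is a product of $O(n^2\log n)$ cyclotomic polynomials. These are monic, so $\Omega\Delta\in\mathbb Z[X,y,y^{-1}]$.

*The degree.* There are $2\varphi(l)$ roots $\eta$ for each $l$. We use the standard asymptotics $\sum_{l\le x}\varphi(l)/l\sim6x/\pi^2$, in which $6$ becomes $4$ if $l$ is restricted to odd values. In Case B,
$$\frac{\deg\Omega}{n^3}\to\frac{12}{\pi^2}\int_0^\infty\Bigl(16x(1-x)_++(1-4x)_+^2+x\min\{\tfrac52,\,2(1-x)_++(3-2x)_+\}\Bigr)dx .$$
This limit equals
$$\frac{12}{\pi^2}\Bigl(\frac83+\frac1{12}+\frac{35}{24}-\frac{125}{768}\Bigr)=\frac{3107}{64\pi^2}.$$

In Case A the first two terms of $E(\eta)$ contribute asymptotically $\bigl(2(s+1)+\frac1{s+1}\bigr)n^3/\pi^2$. It remains to sum $\rho(\eta)$. The equation $wq^k=1$ reads $\eta^{2k+1}=\delta^k$.

If $\delta=1$, it is solvable only when $\eta$ has odd order $m$, and then $k_\pm=m/2+O(1)$. Thus
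$$\sum_\eta\rho(\eta)\sim\sum_{m\text{ odd}}\varphi(m)(n-m)_+\sim\frac{2n^3}{3\pi^2}.$$

If $\delta=-1$, it forces $\eta^2$ to have odd order $m$ dividing $2k+1$. There are $2\varphi(m)$ such $\eta$. For each of them the solutions $k$ form one class modulo $l=2m$, so $2k+1$ is congruent to one of $\pm m$ modulo $4m$. Hence $k_+$ and $k_-$ are $m/2+O(1)$ and $3m/2+O(1)$ in some order, and
$$\sum_\eta\rho(\eta)\sim\sum_{m\text{ odd}}\varphi(m)\bigl((n-m)_++(n-3m)_+\bigr)\sim\frac{20n^3}{27\pi^2}.$$

For both signs of $\delta$ we may therefore take
$$\theta=\frac1{\pi^2}\Bigl(2(s+1)+\frac1{s+1}+\frac{20}{27}\Bigr),\tag{10}$$
which gives the stated values. ∎

*Proof of Theorem 1.* Put $y_0=\varepsilon/\alpha$ and $\xi_0=\xi(y_0)$. By Proposition 1 there is a minor $\Delta$ of order at least $h-s-1$ with $\Delta(y_0,\xi_0)\ne0$.

Suppose that $\xi_0$ is algebraic, and let $v$ be a positive integer such that $v\xi_0$ is an algebraic integer. Since $y_0$ is a unit and not a root of unity, Theorem 2 shows that
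$$Z=v^h\,\Omega(y_0)\,\Delta(y_0,\xi_0)$$
is a nonzero algebraic integer.

For fixed $x$ with $|x|<1$, the numbers $\log|\Phi_m(x)|$ are bounded uniformly in $m$, where $\Phi_m$ is the $m$th cyclotomic polynomial. Hence
$$\log|\Omega(\varepsilon/\alpha)|=o(n^3),\qquad \log|\Omega(\varepsilon/\beta)|\le(\theta+o(1))n^3\log\alpha.\tag{11}$$

*Parts (a) and (c).* Use Case A with $s=3$ for (a), and Case B for (c). By (1) and since $\omega^2\in\mathbb Z$, a nontrivial linear relation gives integers $c_r$, not all zero, for which $\omega\xi_0\in\mathbb Q$. By (2), the conjugate of $\xi_0$ in $\mathbb Q(\omega)$ is $\xi(\varepsilon/\beta)$. So Proposition 2 applies at both embeddings, and at each of them
$$\log|\Delta|\le-h\lambda+O(n^2).$$
The sum of $h\lambda$ over the two embeddings is asymptotic to $n^3\log\alpha$ in Case A and to $5n^3\log\alpha$ in Case B. We have $\theta<1$ in Case A and $\theta<5$ in Case B. By (11), the norm of $Z$ tends to $0$ as $n\to\infty$, which is impossible.

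*Part (b).* Use Case A with $s=1$ and $c_0=1$, so that $P=1$. We first show that for $y\in\{\varepsilon/\alpha,\varepsilon/\beta\}$, every minor of order at least $n-2$ satisfies
$$\log|\Delta(y,X)|\le-n\lambda+\tau n^3\log\alpha+O(n^2).\tag{12}$$
Here $\tau=-\frac1{12}$ if $X=\xi(y)$, and $\tau=\frac{25}{48}$ for any fixed $X\in\mathbb C$.

A check on the basis functions gives $\mathcal L_{y,X}(R(z))=\mathcal L_{y/q,-X}(z^{-1}R(1/z))$. Since $2d=n-1$, it follows that
$$M_{i,k}(y,X)=-q^{-n(n+1)/2}M_{n-1-i,\,n-1-k}(y/q,-X).$$
The map $y\mapsto y/q$ interchanges $\varepsilon/\alpha$ and $\varepsilon/\beta$. By (2), it is therefore enough to prove (12) for $y=y_0$, where $|q|=\alpha^{-2}$ and $\lambda=0$.

Let $X=\xi_0$. For $i\ge d$, formula (6) gives
$$M_{i,k}=\sum_{t\ge1}\frac{y^t}{D(q^t)}\,q^{t(i-d)}q^{tk}.$$
The minor contains $m=n/2+O(1)$ such rows. Expand along these rows and apply the Cauchy–Binet formula to the sum over $t$. Each term contains two determinants of the form $\det(q^{t_bk_c})_{b,c\le m}$, with distinct $t_b\ge1$ and distinct $k_c\ge0$. By the rearrangement inequality, each has modulus at most $m!\,|q|^{(m^3-m)/6}$. The other factors, summed over all terms, contribute $e^{O(n^2)}$. This proves (12) with $\tau=-\frac1{12}$.

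For arbitrary $X$, apply (8) with
$$N=M(y_0,\xi_0),\qquad \gamma_j=(X-\xi_0)\,\frac{y^{-j}z_j^{-d}}{D_j}.$$
The entries of $N$ are at most $e^{O(n)}$, and $|D_j|\asymp|q|^{-j(j-1)/2}$. Let $S=\{j_1>j_2>\cdots\}$. Each determinant in the $z_j$ has modulus at most $|S|!\,|q|^{-\sum_b(n-b)j_b}$. So the corresponding term is at most $|q|^{-W}e^{O(n^2)}$, where
$$W=\sum_b\Bigl(\bigl(\tfrac32n-2b\bigr)j_b-\tfrac12j_b^2\Bigr),\qquad 0\le j_b\le n+1-b .$$
Maximizing each summand separately, we find
$$\frac W{n^3}\le\int_0^{1/2}(1-x)\bigl(1-\tfrac32x\bigr)\,dx+\int_{1/2}^{3/4}\tfrac12\bigl(\tfrac32-2x\bigr)^2dx+O\Bigl(\frac1n\Bigr)=\frac{25}{96}+O\Bigl(\frac1n\Bigr).$$
There are $e^{O(n)}$ terms, so (12) holds with $\tau=\frac{25}{48}$.

The number $\psi=\omega\xi_0=\sum\varepsilon^t/U_t$ is irrational by (a). Suppose that it is quadratic, and put $K=\mathbb Q(\omega,\psi)$. Exactly half of the embeddings of $K$ send $y_0$ to $\varepsilon/\beta$. Exactly half fix $\psi$, and by (2) these send $(y_0,\xi_0)$ to a pair of the form $(y,\xi(y))$. Averaging (11) and (12) over all embeddings gives
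$$0\le\frac{\log|N_{K/\mathbb Q}Z|}{[K:\mathbb Q]}\le\frac12\Bigl(\theta-1-\frac1{12}+\frac{25}{48}+o(1)\Bigr)n^3\log\alpha .$$
The bracket equals $\theta-\frac9{16}+o(1)$, which is negative for large $n$ because $\theta<0.532$. This contradiction completes the proof. ∎

For $s=5$ the constant (10) exceeds $1$, so the argument does not reach $\zeta_F(5)$. We end with the question that this leaves open.

**Problem 2.** *Prove that $\zeta_F(s)$ is irrational for every odd $s\ge5$.*

## References

[AJ] R. André-Jeannin, Irrationalité de la somme des inverses de certaines suites récurrentes, *C. R. Acad. Sci. Paris Sér. I* **308** (1989), 539–541.

[Be] J.-P. Bézivin, Sur les propriétés arithmétiques d'une fonction entière, *Math. Nachr.* **190** (1998), 31–42.

[BV] P. Bundschuh and K. Väänänen, Arithmetical investigations of a certain infinite product, *Compositio Math.* **91** (1994), 175–199.

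[DNNS] D. Duverney, Ke. Nishioka, Ku. Nishioka and I. Shiokawa, Transcendence of Rogers–Ramanujan continued fraction and reciprocal sums of Fibonacci numbers, *Proc. Japan Acad. Ser. A* **73** (1997), 140–142.

[Fa] A. Fauzan, $\zeta(5)$ is irrational, preprint (2026).

[JM] F. Jouhet and E. Mosaki, Irrationalité aux entiers impairs positifs d'un $q$-analogue de la fonction zêta de Riemann, *Int. J. Number Theory* **6** (2010); arXiv:0712.1762.

[KRZ] C. Krattenthaler, T. Rivoal and W. Zudilin, Séries hypergéométriques basiques, $q$-analogues des valeurs de la fonction zêta et séries d'Eisenstein, *J. Inst. Math. Jussieu* **5** (2006), 53–79.

[KRVZ] C. Krattenthaler, I. Rochev, K. Väänänen and W. Zudilin, On the non-quadraticity of values of the $q$-exponential function and related $q$-series, *Acta Arith.* **136** (2009), 243–269.

[La] L. Lai, The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$, arXiv:2610.06838 (2026).

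[Mu] M. Ram Murty, The Fibonacci zeta function, in: *Automorphic Representations and L-Functions*, Tata Inst. Fund. Res., Mumbai, 2013.

[Zu1] W. Zudilin, On a combinatorial problem of Asmus Schmidt, *Electron. J. Combin.* **11** (2004), R22; arXiv:math/0311195.

[Zu2] W. Zudilin, On the irrationality of generalized $q$-logarithm, *Res. Number Theory* **2** (2016); arXiv:1601.02688.
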